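\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{assum}[theo]{Assumption}
\newtheorem{rema}[theo]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\s}{\sigma}
\newcommand{\be}{\beta}
\newcommand{\ka}{\kappa}
\newcommand{\bu}{\bar U}
\newcommand{\bv}{\bar v}
\newcommand{\bh}{\bar h}
\newcommand{\bp}{\bar p}
\newcommand{\uw}{\underline w}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}

\title[Quantitative inviscid limits for outflow]{Quantitative Inviscid Limits for Barotropic Flows with General Viscosity and Outflow Boundary Conditions}
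\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the one-dimensional barotropic Navier--Stokes system on the half line with a subsonic outflow condition. We prove that its solutions converge to the small BV solution of the Euler system for every viscosity law that is bounded near vacuum and comparable to $\rho^\alpha$, $\alpha\ge0$, at high density. Earlier results tied $\alpha$ to the adiabatic exponent and excluded constant viscosity.

The convergence comes with an explicit algebraic rate and with a quantitative stability estimate. The pressure need not be a power law, and the boundary velocity may depend on time. The same result holds on the whole line.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A gas leaving a pipe, or water leaving a channel, is modeled by the barotropic Euler equations on a half line. Solutions form shocks, and viscosity is expected to decide which weak solution and which boundary condition are the physical ones. For data of small total variation this becomes a precise question: do the solutions of the Navier--Stokes system converge to the small BV solution of the Euler system?

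Meng and Vasseur \cite{MV} gave a positive answer for subsonic outflow, following the theorem of Chen, Kang and Vasseur \cite{CKV} on the whole line. Both results tie the viscosity to the pressure $p=\rho^\gamma$. The viscosity must grow like $\rho^\alpha$ with $\gamma-1\le\alpha\le\gamma$, and with $\alpha=\gamma-1$ if $\gamma\le5/3$. This leaves out constant viscosity, as well as the hard-sphere law $\alpha=(\gamma-1)/2$. Neither result gives a rate of convergence.

In this paper we remove the relation between the two exponents. Theorem~\ref{main} covers all $\gamma\ge1$ and all $\alpha\ge0$, and it bounds the distance to the Euler solution explicitly. For constant viscosity and well-prepared data that are constant at infinity, the error is $O(\nu^{1/14})$. The proof does not use compensated compactness. It also applies to the Cauchy problem, see Theorem~\ref{line}.

\section{Precise statement of the results}
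On $x>0$, we compare the Euler system
\begin{equation}\label{E}
\rho_t+(\rho u)_x=0,\qquad(\rho u)_t+(\rho u^2+p(\rho))_x=0,\qquad u(0,t)=u_B(t),
\end{equation}
with the Navier--Stokes system
\begin{equation}\label{NS}
\begin{cases}
\rho^\nu_t+(\rho^\nu u^\nu)_x=0,\\
(\rho^\nu u^\nu)_t+\bigl(\rho^\nu(u^\nu)^2+p(\rho^\nu)\bigr)_x=\nu\bigl(\mu(\rho^\nu)u^\nu_x\bigr)_x,\\
u^\nu(0,t)=u_B^\nu(t).
\end{cases}
\end{equation}

\begin{assum}\label{ass}
We have $p\in C^\infty(0,\infty)$ and $\mu\in C^1(0,\infty)$. The functions $p$, $p'$, $2p'+\rho p''$ and $\mu$ are positive, and $\mu$ is bounded on $(0,1]$. For some $\gamma\ge1$ and $\alpha\ge0$, the ratios $p'(\rho)/\rho^{\gamma-1}$ and $\mu(\rho)/\rho^\alpha$ stay between positive constants on $[1,\infty)$.
\end{assum}

We fix a subsonic outflow state $U_*=(\rho_*,\rho_*u_*)$, that is,
\begin{equation}\label{sub}
\rho_*>0,\qquad-\sqrt{p'(\rho_*)}<u_*<0.
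\end{equation}
The Euler data $U^0=(\rho^0,\rho^0u^0)$ and $u_B$ will satisfy
\begin{equation}\label{small}
U^0-U_*\in L^2(\mathbb R_+),\qquad\TV(U^0)+\|u_B-u_*\|_{L^\infty}+\TV(u_B)\le\e.
\end{equation}
The small BV solution $U^E=(\rho^E,\rho^Eu^E)$ of \eqref{E} is the trajectory of the standard Riemann process \cite{AC,CG}, recalled in Lemma~\ref{process}. In the setting of \cite{MV} it is the unique small BV entropy solution \cite{KMOV}.

A \emph{strong solution} $U^\nu=(\rho^\nu,\rho^\nu u^\nu)$ of \eqref{NS} on $[0,T]$ has density bounded above and away from zero, with bounds that may depend on $\nu$, and satisfies
\[
\rho^\nu-\rho_*\in L^\infty(0,T;H^1),\qquad u^\nu-u_*\in L^\infty(0,T;H^1)\cap L^2(0,T;H^2).
\]
We always take $u_B^\nu\in W^{1,1}(0,T)$ with $\|u_B^\nu-u_*\|_{L^\infty}+\TV(u^\nu_B)\le\e$. The initial value $U^\nu_0$ need not be small in BV or in $L^\infty$. Set
\[
\mathcal H(U|U^0)=\int\Bigl(\frac{\rho|u-u^0|^2}2+\Pi(\rho|\rho^0)\Bigr)dx,\qquad\Pi(\rho|\bar\rho)=\rho\int_{\bar\rho}^\rho\frac{p(s)-p(\bar\rho)}{s^2}\,ds.
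\]
The distance between the two sets of data is measured by
\begin{equation}\label{Enu}
E^\nu=\mathcal H(U_0^\nu|U^0)+\nu^2\int\frac{\mu(\rho_0^\nu)^2}{(\rho^\nu_0)^3}|\partial_x\rho_0^\nu|^2dx+\int_0^T|u_B^\nu-u_B|^2dt.
\end{equation}

\begin{theo}\label{main}
Let Assumption~\ref{ass} and \eqref{sub} hold, and put
\[
\theta=\frac1{14}\min\Bigl\{1,\frac{2\gamma}{\alpha+\gamma}\Bigr\}.
\]
There is $\e>0$, depending only on $p,\mu,U_*$, with the following property. Let $U^0,u_B$ satisfy \eqref{small}, and let $T,L>0$. There is a constant $C$ such that, for all $\nu\in(0,1]$, all $R\ge1$, and every strong solution of \eqref{NS} on $[0,T]$ with $E^\nu\le1$,
\begin{multline}\label{rate}
\sup_{t\le T}\|\rho^\nu(t)-\rho^E(t)\|_{L^1(0,L)}+\|\rho^\nu u^\nu-\rho^Eu^E\|_{L^1((0,L)\times(0,T))}\\
\le C\Bigl(\sqrt{E^\nu}+\|U^0-U_*\|_{L^2(R,\infty)}+\sqrt R\,\nu^\theta\Bigr).
\end{multline}
The constant $C$ depends only on $p,\mu,U_*,T,L$ and $\|U^0-U_*\|_{L^2}$.
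\end{theo}

Call $(U_0^\nu)$ \emph{adapted} to a datum $W^0$ if the densities converge to that of $W^0$ in $L^1$, and if $\mathcal H(U^\nu_0|W^0)$ and the second term of \eqref{Enu} tend to zero. The adapted families of \cite{MV} have these properties.

\begin{coro}\label{cor}
In the setting of Theorem~\ref{main}, the following hold.
\begin{enumerate}
\item If $E^\nu\to0$, then $U^\nu\to U^E$ in $L^1((0,L)\times(0,T))$.
\item If $U^0=U_*$ for large $x$ and $E^\nu=O(\nu)$, as for data mollified at scale $\nu$, then the left side of \eqref{rate} is $O(\nu^\theta)$.
\item Let $W^0$ be bounded and away from vacuum, with $\mathcal H(W^0|U^0)<1$. If $(U^\nu_0)$ is adapted to $W^0$ and $u_B^\nu\to u_B$ in $L^2$, then every weak limit $W$ of $U^\nu$ satisfies
\[
\|W-U^E\|_{L^1((0,L)\times(0,T))}\le C\,\mathcal H(W^0|U^0)^{1/2}.
\]
\end{enumerate}
\end{coro}
\begin{proof}
Part (2) is immediate. For (1) and (3), let $\nu\to0$ and then $R\to\infty$ in \eqref{rate}. In (3), use $E^\nu\to\mathcal H(W^0|U^0)$ and the weak lower semicontinuity of the norm.
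\end{proof}

For $C^1$ viscosities, parts (1) and (3) contain the two main theorems of \cite{MV}. The next result extends the theorems of \cite{CKV} in the same way.

\begin{theo}\label{line}
Let Assumption~\ref{ass} hold, and let $U_*$ be any state with $\rho_*>0$. Theorem~\ref{main} holds for the Cauchy problem on $\mathbb R$, with the boundary data omitted, $(0,L)$ replaced by $(-L,L)$, and $(R,\infty)$ replaced by $\{|x|>R\}$.
\end{theo}

These theorems are a priori estimates: they apply to any strong solution for as long as it exists. Remark~\ref{exist} discusses existence. We do not expect $\theta$ to be optimal. The natural conjecture is the rate $\sqrt\nu$ up to logarithms, and we do not reach it. We also do not prove BV or $L^\infty$ bounds on $U^\nu$ that are uniform in $\nu$.

\section{Stability of small BV solutions}
Small BV solutions were constructed by Glimm \cite{Glimm}, and their $L^1$ theory is presented in \cite{Bressan}. For artificial viscosity, Bianchini and Bressan \cite{BB} proved the inviscid limit through uniform BV bounds. Bressan and Yang \cite{BY} then obtained the rate $\sqrt\nu|\ln\nu|$.

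For the Navier--Stokes system with constant viscosity, Chen and Perepelitsa \cite{CP} proved that a subsequence converges to a finite-energy weak solution. Their method does not identify the limit. For constant viscosity and discontinuous limits, the limit has been identified for particular wave patterns and suitably constructed viscous solutions. The recent work of Li, Wang and Wang \cite{LWW} treats two interacting shocks and surveys this literature.

\subsection{$a$-contraction with shifts}
Kang and Vasseur \cite{KV1,KV2} proved that a weak viscous shock is contractive for a weighted relative entropy, up to a shift, under arbitrarily large perturbations. The relation between $\alpha$ and $\gamma$ comes from their treatment of large values. The isothermal case is studied in \cite{EEKO}. We use their weight, their truncation and their nonlinear Poincar\'e inequality.

Chen, Krupa and Vasseur \cite{CKrV} combined such contractions with front tracking at the inviscid level. Chen, Faile and Krupa \cite{CFK} made this quantitative by inserting the dissipation of the shifts into the error formula of the Lipschitz semigroup. Section~\ref{sec:euler} follows their idea. These results concern bounded solutions with strong traces; see also \cite{Tal}. They do not apply to Navier--Stokes limits, which are not known to be bounded.

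The viscous front tracking was introduced in \cite{CKV}. From that paper we take the decay of the weight at interactions and an integration by parts near vacuum.

\subsection{With boundaries}
The inviscid weak-BV theory for inflow and outflow is due to Kang, Meng, Oh and Vasseur \cite{KMOV}. At the viscous level, the boundary can move arbitrarily fast in Lagrangian coordinates. Meng and Vasseur \cite{MV} observed that the entropy leaving the domain pays for such motion. We use this observation, but we replace their merging procedure by a slower artificial boundary. In place of non-physical waves we delete very small fronts, in the spirit of \cite{Ris}.

\section{Uniform bounds}
Throughout, $C$ and $c$ are positive constants depending only on $p,\mu,U_*$. Constants $C_T$ may also depend on $T$, $L$ and $\|U^0-U_*\|_{L^2}$.

We drop the superscript $\nu$ on the solution and pass to the mass coordinate
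\[
y=y_b(t)+\int_0^x\rho\,dx',\qquad y_b(t)=\int_0^t\rho(0,t')|u_B^\nu(t')|\,dt'.
\]
Integrals in $y$ are over $(y_b(t),\infty)$ unless stated otherwise. We now regard $p$ as a function of $v=1/\rho$, so that $p'<0<p''$. Let $Q'=-p$ and $c_*=\sqrt{-p'(v_*)}$, and identify $U_*$ with $(v_*,u_*)$. With the effective velocity $h$ of Bresch and Desjardins \cite{BD}, system \eqref{NS} becomes
\begin{equation}\label{L}
v_t=u_y,\qquad h_t+p(v)_y=0,\qquad h=u-j,\qquad j=\nu b\,v_y=-\nu m\,p(v)_y,
\end{equation}
where $b(v)=\mu(1/v)/v$ and $m=b/|p'|$. For $U=(v,h)$ and $\bu=(\bv,\bh)$ close to $U_*$, write
\[
\bp=p(\bv),\qquad w=p(v)-\bp,\qquad k=h-\bh,\qquad\eta=\eta(U|\bu)=Q(v|\bv)+\tfrac12k^2.
\]
Here $f(v|\bv)=f(v)-f(\bv)-f'(\bv)(v-\bv)$. By convexity,
\begin{equation}\label{conv}
Q(v|\bv),\ p(v|\bv)\ge c\min\{|v-\bv|^2,|v-\bv|\},\qquad Q(v|\bv)\le Cv\ \text{ if }v\ge2v_*.
\end{equation}
Let $B=Q(v|\bv)/v$. Since $B\ge cv^{-\gamma}$ for small $v$ and $B\ge c$ for large $v$,
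\begin{equation}\label{B}
|w|+|1/v-1/\bv|\le C(\sqrt B+B).
\end{equation}
For two reference states $\bu_\pm$ we have the identity
\begin{equation}\label{three}
\eta(U|\bu_+)=\eta(U|\bu_-)+\eta(\bu_-|\bu_+)+(\bp_+-\bp_-)(v-\bv_-)-(\bh_+-\bh_-)(h-\bh_-).
\end{equation}
Together with \eqref{conv}, it gives
\begin{equation}\label{quasi}
\eta(U|\bu_+)\le C\eta(U|\bu_-)+C|\bu_+-\bu_-|^2.
\end{equation}

Using a smooth cutoff, split $b=b_1+b_2$ with $b_i\ge0$, $b_2=0$ for $v\le2v_*$, and $b_1=0$ for $v\ge3v_*$. Split $m$ and $j$ accordingly. Assumption~\ref{ass} gives $b_2\le C$ and
\begin{equation}\label{m1}
c\,(1+w_+)^{\alpha/\gamma-1}\one_{\{v\le2v_*\}}\le m_1\le C(1+w_+)^{\alpha/\gamma-1}.
\end{equation}

\begin{lemm}\label{relent}
Let $a\in[1,2]$ and $\bu$ be Lipschitz in $(y,t)$, with $|\bu-U_*|\le C\e$. Assume that $a$ is constant and $\bu=U_*$ for large $y$. Then
\[
\frac d{dt}\int a\eta\,dy\le\int\mathcal I\,dy+\int(aw)_yj_2\,dy+\bigl(C|u_B^\nu-\bh|^2-cB\bigr)\big|_{y=y_b},
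\]
where
\[
\mathcal I=a_t\eta+a_ywk+(aw)_yj_1+a\bigl[\bp_t(v-\bv)-w\bh_y-k(\bh_t+\bp_y)\bigr].
\]
\end{lemm}
\begin{proof}
By \eqref{L}, $\eta_t=-wu_y+\bp_t(v-\bv)-k(w_y+\bp_y+\bh_t)$. Write $u_y=(u-\bh)_y+\bh_y$, integrate the first part by parts, and use $u-\bh=k+j$. This gives the two integrals.

The boundary contributes at most $a[w(u_B^\nu-\bh)-y_b'Q(v|\bv)]$. Indeed, the part of $k^2$ that leaves the domain has a good sign and can be discarded, so no trace of $h$ is needed. Now $y_b'Q(v|\bv)=|u_B^\nu|B\ge cB$ and $|u_B^\nu-\bh|\le C\e$. We conclude by \eqref{B} and Young's inequality.
\end{proof}

\begin{lemm}\label{unif}
Let $D(t)=\nu\int b|p'|v_y^2\,dy$ and $q=(\alpha-\gamma)_+/(\alpha+\gamma)$. If $E^\nu\le1$, then
\[
\sup_{t\le T}\Bigl(\int\bigl(\eta(U|U_*)+j^2\bigr)dy+\int_0^L\rho\,dx\Bigr)+\int_0^TD\,dt\le C_T,
\]
and $\nu\|m_1\|_{L^\infty}\le C_T\nu^{1-q}(1+D)^q$.
\end{lemm}
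\begin{proof}
We have $\Pi=\rho Q(v|\bv)$, and the second term of \eqref{Enu} equals $\int j^2dy$ at $t=0$. Hence $\int\eta(U|U_*)\,dy\le C_T$ initially, by \eqref{quasi}. Lemma~\ref{relent} with $a=1$ and $\bu=U_*$ bounds this quantity at all times, and bounds $\int D\,dt$. The mass bound follows from $\rho\le C+C\Pi(\rho|\rho_*)$.

The set $\{v<v_*/2\}$ has measure at most $C_T$, and on it $|(v^{-(\alpha+\gamma)/2})_y|^2\le Cb|p'|v_y^2$. Thus
\[
\|\rho\|_{L^\infty}^{\alpha+\gamma}\le C_T(1+D/\nu).
\]
This gives the bound on $m_1$, and also $\nu\|\mu(\rho)\|_{L^\infty}\le C_T(1+D)$.

For $j$ we use the physical energy. Let $\underline u=u_*+(u_B^\nu-u_*)\chi(x)$, where $\chi$ is smooth, $\chi(0)=1$, and $\chi=0$ for $x\ge1$. The quantity $H=\int\bigl(\frac12\rho(u-\underline u)^2+\Pi(\rho|\rho_*)\bigr)dx$ satisfies
\[
H'+\nu\int\mu u_x^2\,dx\le\int\Bigl(\nu\mu u_x\underline u_x-\rho(u-\underline u)(\underline u_t+u\underline u_x)-(p-p_*)\underline u_x\Bigr)dx,
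\]
where $p_*=p(v_*)$, because the boundary term $u^\nu_B\Pi$ is nonpositive. Since $\rho+p\le C(1+\Pi)$, we get
\[
H'\le C_T(1+D)+C(1+|\dot u_B^\nu|)(1+H).
\]
Gronwall's lemma bounds $\int(u-u_*)^2dy$, and hence $\int j^2dy$.
\end{proof}

\begin{rema}\label{exist}
Lemma~\ref{unif} gives $\int\sqrt{Q(v|v_*)}\,b|v_y|\,dy\le C_T/\nu$. Suppose that $\mu\ge c\rho^{1/2}$ for $\rho\le1$, which holds for constant viscosity and for the laws of \cite{MV}. Then $\sqrt{Q(v|v_*)}\,b$ is integrable neither at $0$ nor at $\infty$. So the density stays between positive constants depending on $\nu$ and $T$, but not on the solution. These are the bounds used to continue strong solutions globally in the existence theory of Mellet and Vasseur \cite{MeV}, which is also the one invoked in \cite{CKV,MV}.
\end{rema}

\section{Main idea of the proof}
We build a front tracking approximation $\bu$, depending on $U$, and a weight $a$. We then show that $\cE=\int a\,\eta(U|\bu)\,dy$ stays small. Three points are new.

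First, the shock estimate holds for every $\alpha\ge0$. The shift makes the set of large pressures small inside a shock layer. On that set the dissipation controls $p(v)^{1+\alpha/\gamma}$ pointwise, up to a logarithmic weight. The smallness of the set then absorbs the energy flux, even when $\alpha=0$. The layers have compact support, so the estimates for different fronts decouple.

Second, moving a front in its own direction of propagation, at a frozen time, costs very little entropy. All collisions can therefore be resolved by one simple restart procedure.

Third, the fronts are kept to the right of an artificial boundary which is always subsonic. The gap between the two boundaries is comparable to the entropy bound being proved.

\subsection{Choice of the constants}
We choose small constants in the order $\de_0$, $\de_1$, $\de$, $\e\le\de^3$. They depend only on $p,\mu,U_*$. The first three are fixed in Sections~\ref{sec:weight} and~\ref{sec:shock} and in Lemma~\ref{jump}. From Section~\ref{sec:global} on, $C$ may depend on $\de$, but never on $\e$. Set
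\begin{equation}\label{par}
\ka=\nu^\theta,\qquad\omega=\ka^2,\qquad\ell=\ka^{11},\qquad\varrho=E^\nu+\|U^0-U_*\|^2_{L^2(R,\infty)}+R\ka^2.
\end{equation}
Note that $\nu\le\nu^{1-q}=\ka^{14}$. By Lemma~\ref{unif}, the left side of \eqref{rate} is at most $C_T$. We may therefore assume that $\varrho\le1$ and that $\nu$ is small. In particular $\ka\le\e$.

\section{Construction of the approximate solution}\label{sec:ft}
By \eqref{sub}, we can fix $\lambda_0$ with $|u_*|/v_*<\lambda_0<c_*$. For a number $d>0$ chosen in Proposition~\ref{global}, define the artificial boundary
\[
\bar y_b(t)=d+\int_0^t\min\{y_b',\lambda_0\}\,dt'.
\]
The construction continues as long as $y_b\le\bar y_b$. Let $\bar u_B$ be a step function with $|\bar u_B-u_B|\le\ka$, total variation at most $\e$, and at most $C\e/\ka$ jumps.

\subsection{Fronts and events}
A \emph{configuration} is a finite ordered list of fronts $\be$. Each has a family $1$ or $2$, a strength $\s_\be$, and a position $X_\be\ge\bar y_b$. Positions may coincide. The side \emph{ahead} of a front is the left for family $1$ and the right for family $2$. To \emph{advance} a front is to move it toward that side.

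The strength is the pressure ahead minus the pressure behind. Thus $\s<0$ for shocks and $\s>0$ for rarefactions. Starting from $U_*$ on the far right and following the Lax curves of the $p$-system, a configuration determines a step function $U^\sharp=(v^\sharp,u^\sharp)$ on $\mathbb R$. We call its leftmost velocity $\bar g$.

Each front has the reference speed $s=[p]/[u]=\pm c_*+O(\e)$. For a shock this is the Rankine--Hugoniot speed. For a rarefaction it lies between the two characteristic speeds, and $s[v]+[u]=O(\s^2)$.

Two fronts are \emph{approaching} if a $2$-front lies to the left of a $1$-front, or if they have the same family and one of them is a shock. There are three kinds of \emph{events}.
\begin{itemize}
\item \emph{Interaction.} Two adjacent approaching fronts at the same position are replaced by the two waves solving their Riemann problem.
\item \emph{Reflection.} A leftmost $1$-front at $\bar y_b$ is replaced by the $2$-front with the same right state and the same left velocity.
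\item \emph{Emission.} When $\bar u_B$ jumps, a new leftmost $2$-front is placed at $\bar y_b$, so that $\bar g$ has the same jump.
\end{itemize}
After each event, every rarefaction with $\s>\ka$ is split into $\lceil\s/\ka\rceil$ equal fronts. Every front with $|\s|<\omega$ is deleted, and the other strengths are kept. A deletion changes $U^\sharp$ by $O(\omega)$ to the left of the deleted front, and not at all to its right.

For the initial configuration, let $\hat U(y)$ equal $(1/\rho^0,u^0)$ at the point $x(y,0)$ if $x(y,0)<R$, and $U_*$ otherwise. Since $E^\nu\le1$, we have $\hat U=U_*$ for $y\ge CR$. Approximate $\hat U$ within $\ka$ by a step function which equals $U_*$ for $y\ge CR$, has variation at most $C\e$, and has at most $C\e/\ka$ jumps. Translate it by $d$ and solve the Riemann problem at each jump. Emit a $2$-front to obtain $\bar g=\bar u_B(0+)$. Then split and delete as above.

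Write $p(v^\sharp)=p_*+p^S+p^R$, where $p^S$ and $p^R$ vanish on the far right and jump only at shocks and at rarefactions respectively. Define the Glimm functional
\[
\Upsilon=\sum_{2\text{-fronts}}|\s_\be|+K_1\Bigl(\sum_{1\text{-fronts}}|\s_\be|+V_B\Bigr)+K_2\sum_{\text{approaching}}|\s_\be\s_{\be'}|,
\]
where $V_B$ is the total size of the jumps of $\bar u_B$ not yet emitted.

\begin{lemm}\label{glimm}
For suitable $K_1,K_2,K_3\ge1$ and small $\e$, the following hold along any sequence of advances and events.
\begin{enumerate}
\item $\Upsilon$ does not increase, and $\Upsilon+|U^\sharp-U_*|+\TV(U^\sharp)\le C\e$.
\item At each event or deletion, $p^S$ and $p^R$ change pointwise by at most $K_3|\Delta\Upsilon|$. A reflection or emission changes the leftmost state by at most $C|\Delta\Upsilon|$.
\item The number of fronts plus the number of past deletions is at most $N:=C\e/\ka$. There are at most $\ka^{-4}$ events.
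\item $|\bar g-u_B|\le2\ka$ and $\TV(\bar g)\le C\e$.
\end{enumerate}
\end{lemm}
\begin{proof}
We use the standard estimates \cite[Lemma~7.2]{Bressan}, \cite[Section~4]{CG}. When $\s$ and $\s'$ interact, the outgoing strength in each family differs from the sum of the incoming strengths in that family by $O(|\s\s'|)$. A reflection or emission produces a front of strength $O(\zeta)$, where $\zeta$ is the size of the incoming front or of the jump of $\bar u_B$.

Choose $K_1$ large, then $K_2$ large, then $\e$ small. At an interaction, $\Delta\Upsilon\le-|\s\s'|-\mathfrak c$. Here $\mathfrak c=\min\{|\s|,|\s'|\}$ for a shock and a rarefaction of the same family, and $\mathfrak c=0$ otherwise. At a boundary event, $\Delta\Upsilon\le-\zeta$. At a deletion, $\Delta\Upsilon\le-|\s|$. Advances and splittings leave $\Upsilon$ unchanged. This gives (1). Up to a constant, the same quantities bound the change in the total strength of the shocks, and of the rarefactions, of each family. This gives (2).

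For (3), consider $\sum_\be(\s_\be-\ka/2)_+$. Two rarefactions of the same family never interact, so an event raises this sum by at most $C|\Delta\Upsilon|$. Splitting one front into $n$ lowers it by $(n-1)\ka/2$. Hence splittings add at most $C\e/\ka$ fronts in total. So do emissions, while interactions and reflections add none. Each interaction or reflection lowers $\Upsilon$ by at least $\omega^2=\ka^4$, which bounds the number of events.

Finally, $\bar g-\bar u_B$ changes only at deletions, and by at most $CN\omega\le C\e\ka$ in total. This gives (4).
\end{proof}

\subsection{Smoothing of elementary waves}
Suppose that all \emph{gaps} are at least $3\ell$. By gaps we mean the distances between adjacent fronts and the distance from $\bar y_b$ to the first front. We replace each jump of $U^\sharp$ by a layer $I_\be$, which starts at $X_\be$ and lies ahead of it. The result is $\bu=(\bv,\bh)$.

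In the layer, $\bp=\min\{p_l,p_r\}+|\s|z$, where $z$ runs monotonically through $[0,1]$ so that $\bp$ joins the left and right pressures. The function $\bh$ is affine in $\bp$ and joins the two velocities, so $s\bh_y=\bp_y$. With $Z=z(1-z)$, the profile is defined by
\begin{align}
\nu m(\bv)|\bp_y|&=J+\nu^2\s^2\sqrt Z&&\text{for a shock},\label{prof}\\
|z_y|&=\ka^{-12}(Z+\nu^2\sqrt Z)&&\text{for a rarefaction}.\notag
\end{align}
Here $J=|s|(v^{\rm ch}-\bv)$, and $v^{\rm ch}$ is the affine function of $\bp$ that agrees with $\bv$ at both ends. By Taylor's formula,
\begin{equation}\label{J}
J=A\s^2Z\,(1+O(\e)),\qquad|J_z|\le C\s^2,\qquad A=\frac{p''(v_*)}{2c_*^5}.
\end{equation}

Without the square root, \eqref{prof} is the equation of the exact viscous shock. The square root makes $z$ reach $0$ and $1$ at a finite distance, with zero slope. Since $\nu/|\s|\le\ka^{12}$, we get $|I_\be|\le C\ka^{12}|\ln\nu|\le\ell$. Thus the layers are disjoint and do not touch $\bar y_b$. Differentiating the equations shows that $\bp$ is $C^{1,1}$, with
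\begin{equation}\label{der}
\begin{aligned}
\nu|\bp_y|&\le C\s^2,&\nu|\bp_{yy}|&\le C|\s|(|\bp_y|+\nu)&&\text{for a shock},\\
|\bp_y|&\le C\ka^{-12}\s,&\nu|\bp_{yy}|&\le C\ka^2|\bp_y|+C\nu&&\text{for a rarefaction}.
\end{aligned}
\end{equation}

\subsection{Modified front tracking algorithm}
Between stopping times, a rarefaction moves with speed $s$. A shock moves with speed $s+\sgn(s)\xi$, where the shift $\xi\ge-C\de$ is defined in \eqref{shift}. For small $\de$, all $2$-fronts move to the right faster than $\lambda_0$, and all $1$-fronts move to the left. Adjacent rarefactions of the same family diverge. Hence a gap can shrink only between two approaching fronts, or between $\bar y_b$ and a $1$-front.

We stop when a gap falls to $3\ell$ or when $\bar u_B$ jumps. With time frozen, we then perform the following \emph{restart}, where $d_0=4(N+1)\ell$.
\begin{enumerate}
\item Advance every front by $\ell$.
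\item If a gap caused the stop, choose one such gap, close it by advancing one front, and perform the event. If $\bar u_B$ jumps, perform the emission.
\item If a $2$-front is followed by an adjacent $1$-front at distance less than $d_0$, advance the former to the latter and let them interact. If the first front is a $1$-front at distance less than $d_0$ from $\bar y_b$, advance it and reflect it. Repeat until neither case occurs.
\item Number the fronts $1,\dots,n$ from the left. Advance the $i$-th front by $4i\ell$ if it is a $2$-front, and by $4(n+1-i)\ell$ if it is a $1$-front.
\end{enumerate}
At $t=0$ we perform only steps (3) and (4).

Step (3) terminates by Lemma~\ref{glimm}. In step (4), the gaps of the two types treated in step (3) lose $4n\ell$, and every other gap gains at least $4\ell$. So all gaps are at least $4\ell$ after a restart. Every restart at a positive time contains an event, so there are at most $\ka^{-4}$ of them.

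\section{Weighted relative entropy with shifts}\label{sec:weight}
\subsection{Construction of the weights and shifts}
Let $\bp^S$ and $\bp^R$ be the smoothed versions of $p^S$ and $p^R$, so that $\bp=p_*+\bp^S+\bp^R$. Define
\begin{equation}\label{a}
a=1+\frac{K_3\Upsilon-\bp^S}\de,\qquad\cE(t)=\int a\,\eta(U|\bu)\,dy.
\end{equation}
Then $1\le a\le1+C\de^2$. We have $a_y=-\bp_y/\de$ in shock layers and $a_y=0$ elsewhere.

In a shock layer $I$, write $\av f=\int_If|z_y|\,dy=\int_0^1f\,dz$. For both families, the definition of $\mathcal I$ gives
\begin{equation}\label{r}
\int_I\mathcal I\,dy=|\s|\,\xi r+\cR,\qquad r=-\frac1\de\av\eta+\Bigl\langle a\Bigl(v-\bv-\frac ks\Bigr)\Bigr\rangle,
\end{equation}
where $\cR$ is the value of the integral for $\xi=0$. By \eqref{conv}, for small $\de$,
\begin{equation}\label{rup}
r\le-\frac1\de\av\eta+C\av\eta^{1/2}+C\av\eta\le C\de-\frac1{2\de}\av\eta.
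\end{equation}
The next estimate is proved in Section~\ref{sec:shock}.

\begin{prop}\label{shock}
There is $K_0$, depending only on $p,\mu,U_*$, such that the following holds for all small $\de$. If $r\ge-2\de$, then
\[
\cR+\int_{I\cap\{v>2v_*\}}|\bp_y|\,Q(v|\bv)\,dy\le|\s|\bigl(K_0r^2+C\nu^2\bigr).
\]
\end{prop}

For a given strong solution, $v$ is bounded above and below, and $v_y$ and $k$ are bounded in $L^2$. So the left side above is at most $\Lambda\de^2|\s|$ for some $\Lambda>0$, whatever the time and the position of the layer. This constant depends on the solution, but its size will play no role. We define the shift by
\begin{equation}\label{shift}
\xi=-2K_0r+\Lambda(-r-\de)_+.
\end{equation}
As a function of the position of the shock, $r$ is bounded and Lipschitz, uniformly in time. Hence the equation for this position has a unique Lipschitz solution. By \eqref{rup}, $\xi\ge-C\de$.

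Considering $|r|\le\de$ and $|r|>\de$ separately gives $-\xi r\ge c\de\min\{\xi^2,|\xi|\}$. If $r\ge-2\de$, we use Proposition~\ref{shock} and $K_0r^2\le-\xi r/2$. If $r<-2\de$, we use $\Lambda\de^2\le-\xi r/2$. In both cases,
\begin{equation}\label{Sest}
\int_I\mathcal I\,dy\le-c\de|\s|\min\{\xi^2,|\xi|\}-\int_{I\cap\{v>2v_*\}}|\bp_y|Q(v|\bv)\,dy+C\nu^2|\s|.
\end{equation}

\subsection{Estimate between stopping times}
\begin{prop}\label{between}
Let $\mathcal G=B|_{y=y_b}+\sum_{\rm shocks}|\s_\be|\min\{\xi_\be^2,|\xi_\be|\}$. There is $c_1>0$, depending only on $p,\mu,U_*,\de$, such that between stopping times
\[
\cE'+c_1\mathcal G\le C_T\bigl(\ka^2(1+D)+\nu\cE+|u_B^\nu-u_B|^2\bigr).
\]
\end{prop}
\begin{proof}
We apply Lemma~\ref{relent}. At the boundary $\bh=\bar g$, and $|\bar g-u_B|\le2\ka$. Outside the layers, $\mathcal I=-\nu am_1w_y^2\le0$. The shock layers are covered by \eqref{Sest}.

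\emph{Rarefactions.} In such a layer $a$ is constant, $\bh_y=\bp_y/s\ge0$, $\bh_t+\bp_y=0$, and $\bp_t=-s^2\bh_y$. Therefore
\[
\mathcal I=-\nu am_1w_y(w_y+\bp_y)-a\bh_y\bigl[p(v|\bv)+(s^2+p'(\bv))(v-\bv)\bigr].
\]
Since $|s^2+p'(\bv)|\le C\ka$, the bracket is at least $\frac12p(v|\bv)-C\ka^2$ by \eqref{conv}. The first term is at most $C\nu m_1\bp_y^2$. Lemma~\ref{unif} gives $\nu m_1\le C_T\ka^{14}(1+D)$. With \eqref{conv} and \eqref{der}, we obtain
\begin{equation}\label{Rest}
\int_I\mathcal I\,dy\le-c\int_{I\cap\{v>2v_*\}}|\bp_y|Q(v|\bv)\,dy+C_T\,\s\ka^2(1+D).
\end{equation}

\emph{The parabolic term near vacuum.} Let $\Phi(v)=\int_0^vb_2$ and $\Psi(v)=\int_0^vp\,b_2$. Both are bounded by $CQ(v|\bv)\one_{\{v>2v_*\}}$. We have
\[
(aw)_yj_2=\nu ap'b_2v_y^2+\nu a_y\Psi(v)_y-\nu(a\bp)_y\Phi(v)_y,
\]
and the first term is nonpositive. The functions $a_y$ and $(a\bp)_y$ are Lipschitz and supported in the layers. We integrate by parts and use \eqref{der}, $|\s|\le C\de^3$ and $\ka\le\de$:
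\begin{align*}
\int(aw)_yj_2\,dy&\le C\nu\int_{\{v>2v_*\}}\bigl(|a_{yy}|+|\bp_{yy}|+|a_y\bp_y|\bigr)Q(v|\bv)\,dy\\
&\le C\de^2\int_{\{v>2v_*\}}|\bp_y|Q(v|\bv)\,dy+C\nu\cE.
\end{align*}
For small $\de$, the first term is absorbed by \eqref{Sest} and \eqref{Rest}. Summing over the fronts completes the proof.
\end{proof}

\section{Estimates for the terms localized by shocks}\label{sec:shock}
We prove Proposition~\ref{shock}. We use the following nonlinear Poincar\'e inequality.

\begin{lemm}[{\cite[Proposition~3.3]{KV1}}]\label{poinc}
For every $C_1>0$ there is $\de_0>0$ with the following property. If $\av{W^2}\le C_1$ and $\av{ZW_z^2}<\infty$, then
\[
(1+\de_0)\av{W^2}+\tfrac23\av{W^3}+\de_0\av{|W|^3}-(1-\de_0)\av{ZW_z^2}\le\frac{S^2}{\de_0},
\]
where $S=\av{W^2}+2\av W$.
\end{lemm}

By the symmetry $(y,u,h)\mapsto(-y,-u,-h)$, it suffices to treat a $2$-shock. Then $s>0$, $\bp_y=-|\s||z_y|$, and $\bh_y=-J_y-s\bv_y$. Hence $\cR=\cR_1+\cR_2$, with
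\[
\cR_1=|\s|\Bigl\langle\frac{wk-s\eta}\de+\frac{as\,p(v|\bv)}{|p'(\bv)|}\Bigr\rangle,\qquad\cR_2=\int_I\bigl((aw)_yj_1+awJ_y\bigr)dy.
\]

Let $\uw$ be the truncation of $w$ to $[-\de_1,\de_1]$. Set
\[
W=\uw/\de,\qquad F=\{|w|>\de_1\},\qquad n=k-w/s,\qquad G=\av{\one_{F^c}n^2+\one_F\eta}.
\]
We take $\de_1$ so small that $v_*/2\le v\le2v_*$ on $F^c$. In this section $C'$ may depend on $\de_1$, while $C$ may not.

Since $r\ge-2\de$, \eqref{rup} gives $\av\eta\le C\de^2$. Also $\uw^2\le CQ(v|\bv)$. Therefore
\begin{equation}\label{loc}
\av{W^2}\le C_1,\qquad G\le C\de^2,\qquad\av{\one_F}\le C'\de^2,
\end{equation}
with $C_1$ independent of $\de_1$ and $\de$. This fixes $\de_0$ through Lemma~\ref{poinc}.

Define the dissipation $\cD=\frac\nu{|\s|}\int_Iam_1w_y^2\,dy$, and let $\cD_F$, $\cD_{F^c}$ be its parts over $F$ and $F^c$. By \eqref{prof} and \eqref{J},
\begin{equation}\label{Dlow}
\cD\ge c\av{Zm_1w_z^2},\qquad\cD_{F^c}\ge(1-C\de_1)A\de^2\av{ZW_z^2}.
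\end{equation}

\subsection{Estimates outside the truncation}
Set
\[
\Theta=(1+w_+)^{1+\alpha/\gamma},\qquad\Gamma(w)=\int_0^{\max\{w,-\de_1\}}(1+t_+)^{(\alpha/\gamma-1)/2}\,dt.
\]
By \eqref{m1}, $|\Gamma(w)_z|^2\le Cm_1w_z^2$. By \eqref{loc}, for small $\de$ there is $z_0\in[\frac13,\frac23]$ with $|w(z_0)|\le\de_1/2$. For $z\in F$, the Cauchy--Schwarz inequality and \eqref{Dlow} give
\[
\Theta(z)\le C'\bigl|\Gamma(w(z))-\Gamma(w(z_0))\bigr|^2\le C'\cD\,\Bigl|\int_{z_0}^z\frac{dz'}{z'(1-z')}\Bigr|\le C'\cD\ln\frac1Z.
\]
All powers of $\ln(1/Z)$ are integrable, and $\av{\one_F}\le C'\de^2$. So H\"older's inequality yields
\begin{equation}\label{far}
\av{\one_F\Theta}\le C'\de^{3/2}\cD,\qquad\av{\one_F\Theta^2}^{1/2}\le C'\de^{3/4}\cD.
\end{equation}
Because $\alpha\ge0$, we have $1+|w|+m_1(1+w^2)\le C\Theta$. In particular, the energy flux satisfies
\begin{equation}\label{flux}
\frac1\de\av{\one_F|wk|}\le\frac C\de\av{\one_F\Theta^2}^{1/2}\av{k^2}^{1/2}\le C'\de^{3/4}\cD.
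\end{equation}

\subsection{The hyperbolic part}
We have
\[
wk-s\eta=-\frac s2n^2+\frac{w^2}{2s}-sQ(v|\bv).
\]
The inverse function $v(p)$ has derivatives $-c_*^{-2}$ and $2A/c_*$ at $p_*$. On $F^c$, Taylor expansion in $w$ therefore gives
\[
\frac{w^2}{2s}-sQ(v|\bv)=\frac{2A}3w^3+O(\e w^2+\de_1|w|^3),\qquad\frac{as\,p(v|\bv)}{|p'(\bv)|}=Aw^2(1+O(\de_1)).
\]
On $F$ we use \eqref{flux} and $p(v|\bv)\le C\Theta+C'\eta$. The last term is absorbed by $-s\eta/\de$. Extending the integrals of $\de^2W^2$ and $\de^2W^3$ from $F^c$ to the whole layer costs at most $C\av{\one_F}/\de\le C'\de^{1/2}\cD$, by \eqref{far}. Hence, for small $\de$,
\begin{equation}\label{R1}
\frac{\cR_1}{|\s|}\le A\de^2\av{W^2+\tfrac23W^3}+C\de_1\de^2\av{W^2+|W|^3}-\frac c\de G+C'\de^{1/2}\cD.
\end{equation}

\subsection{The parabolic part}
Let $\bar j=-\nu m(\bv)\bp_y=J+\nu^2\s^2\sqrt Z$. It vanishes at both ends of $I$, so
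\[
\int_Ia\uw J_y\,dy=-\int_I(a\uw)_y\bar j\,dy+O(\nu^2\s^2).
\]
Since $\uw_y=0$ on $F$, this gives
\[
\cR_2=\int_{F^c}(aw)_y(j_1-\bar j)\,dy+\int_F\bigl((aw)_yj_1-a_y\uw\bar j+a(w-\uw)J_y\bigr)dy+O(\nu^2\s^2).
\]
Recall that $\nu|\bp_y|\le C\s^2\le C\de^6$ and $|a_y|=|\bp_y|/\de$.

On $F^c$ we have $j_1-\bar j=-\nu m_1w_y+O(\nu|w\bp_y|)$. By Young's inequality, the first integrand is at most
\[
-(1-\de)\nu am_1w_y^2+C\de^{-3}\nu w^2\bp_y^2\le-(1-\de)\nu am_1w_y^2+C\de^3w^2|\bp_y|.
\]
On $F$ we use $j_1=-\nu m_1(w_y+\bp_y)$, $|\bar j|\le C\s^2$ and $|J_y|\le C|\s\bp_y|$. The second integrand is at most
\[
-\tfrac12\nu am_1w_y^2+C\nu m_1(\bp_y^2+a_y^2w^2)+C(1+|w|)|\bp_y|\le-\tfrac12\nu am_1w_y^2+C\Theta|\bp_y|.
\]
With \eqref{far}, we obtain
\begin{equation}\label{R2}
\frac{\cR_2}{|\s|}\le-(1-\de)\cD_{F^c}-\tfrac12\cD_F+C\de^5\av{W^2}+C'\de^{3/2}\cD+C\nu^2.
\end{equation}

\subsection{Proof of Proposition~\ref{shock}}
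Take $\de$ small in terms of $\de_1$. Then the dissipation terms in \eqref{R1} and \eqref{R2} add up to at most $-(1-\de_1)\cD_{F^c}$. If $C\de_1\le\de_0/2$, then \eqref{Dlow} and Lemma~\ref{poinc} give
\begin{equation}\label{R3}
\frac{\cR}{|\s|}\le A\de^2\Bigl(\frac{S^2}{\de_0}-\frac{\de_0}2\av{W^2}\Bigr)-\frac c\de G+C\nu^2.
\end{equation}

It remains to compare $S$ with $r$. On $F^c$,
\[
\eta=\frac{w^2}{c_*^2}+O(\de_1w^2+|wn|+n^2),\qquad a\Bigl(v-\bv-\frac ks\Bigr)=-\frac{2w}{c_*^2}+O(\de_1|w|+|n|).
\]
On $F$, the integrands defining $r$ and $\de S$ are both bounded by $C'\eta/\de$. By \eqref{loc}, $G/\de\le C\sqrt G$ and $\av{\one_{F^c}|wn|}/\de\le C\sqrt G$. Therefore
\[
\bigl|r+\de S/c_*^2\bigr|\le C\de_1\de\av{W^2}^{1/2}+C'\sqrt G,
\]
and consequently
\[
\de^2S^2\le Cr^2+C\de_1^2\de^2\av{W^2}+C'G.
\]
Insert this into \eqref{R3}. Choose $\de_1$ small in terms of $\de_0$, and then $\de$ small in terms of $\de_1$. With $K_0=CA/\de_0$, we get
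\[
\cR/|\s|\le K_0r^2-G+C\nu^2.
\]
Since $\{v>2v_*\}\subset F$, the integral in Proposition~\ref{shock} is at most $|\s|G$. \qed

\section{Stopping times and global-in-time estimates}
\subsection{Estimate of the weighted norm at a restart}
\begin{lemm}\label{jump}
Let $\pm$ denote values after and before a restart at a positive time, and put $\Sigma=\|\bu_+-\bu_-\|_{L^2(y_b,\infty)}$. For small $\de$,
\[
\cE_+\le\cE_-+C\Sigma\sqrt{\cE_-}+C\Sigma^2.
\]
\end{lemm}
\begin{proof}
We claim that, pointwise,
\begin{equation}\label{mono}
a_+\le a_-,\qquad a_++\bp_+/\de\le a_-+\bp_-/\de.
\end{equation}
By \eqref{a}, this means that $K_3\Upsilon-\bp^S$ and $K_3\Upsilon+\bp^R$ do not increase.

Advancing a shock raises $p^S$, and advancing a rarefaction lowers $p^R$. The pressure profile of a layer lies between the sharp jump at $X_\be$ and the same jump advanced by $\ell$. So the claim holds when the layers are replaced by the sharp fronts of step (1), and when the final fronts are smoothed again. It holds at events and deletions by Lemma~\ref{glimm}(2). This proves \eqref{mono}.

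Write $\eta_-=\eta(U|\bu_-)$ and $\Delta=|\bu_+-\bu_-|$. By \eqref{three},
\[
a_+\eta(U|\bu_+)-a_-\eta_-\le(a_+-a_-)\eta_-+a_+(\bp_+-\bp_-)(v-\bv_-)+C\Delta(\Delta+\sqrt{\eta_-}).
\]
Where $v\le2v_*$, the middle term is at most $C\Delta\sqrt{\eta_-}$. Where $v>2v_*$, it is at most $C\de(a_--a_+)\eta_-$ by \eqref{mono} and \eqref{conv}, and the first term absorbs it. Integration completes the proof.
\end{proof}

\subsection{Global-in-time estimate}\label{sec:global}
Let $\mathcal F(t)=\cE(t)+c_1\int_0^t\mathcal G\,dt'$.

\begin{prop}\label{global}
For small $\e$ and $\nu$, there are $e=C_T\varrho$ and $d=Ce$ such that the construction is defined on $[0,T]$, and
\[
\mathcal F\le e,\qquad0\le\bar y_b-y_b\le d.
\]
\end{prop}
\begin{proof}
If $y_b'=|u_B^\nu|/v>\lambda_0$, then $v\le v_*-c$ at the boundary. Hence $(y_b'-\lambda_0)_+\le CB$. So the bound $\mathcal F\le e$ implies $\int(y_b'-\lambda_0)_+dt\le C_2e$, with $C_2$ independent of $T$ and $\e$. We set $d=2C_2e$. Then $d/2\le\bar y_b-y_b\le d$ as long as $\mathcal F\le e$.

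Assume that $\mathcal F\le e$ on $[0,t)$, where $t=0$ is allowed. We show that $\mathcal F(t+)\le e/2$. By Proposition~\ref{between} and the finiteness of the number of restarts, this proves the result.

First we locate the fronts. Since $|\s_\be|\ge\omega$, we have $|\xi_\be|\le1+\mathcal G/\omega$. All restarts together move the rightmost front by at most $C\ka^{-4}d_0\le C$. Thus all fronts lie within a distance
\begin{equation}\label{Lf}
L_f=C(R+T+e/\omega)
\end{equation}
of $y_b$.

Next, let $\Sigma_{\rm tot}$ be the sum of the $L^2(y_b,\infty)$ norms of all changes made to the approximate solution at frozen times in $[0,t]$. There are three kinds of changes.
\begin{itemize}
\item There are at most $C\ka^{-4}$ operations that advance fronts or that add or remove the smoothing. Each has norm at most $C\sqrt{d_0}\le C\ka^5$.
\item A reflection or emission changes the solution only on $(y_b,\bar y_b)$. By Lemma~\ref{glimm}, these changes add up to at most $C\e\sqrt d$.
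\item There are at most $N$ deletions, each of norm at most $C\omega\sqrt{L_f}$.
\end{itemize}
Interactions and splittings do not change $U^\sharp$. Since $N=C\e/\ka$ and $\omega=\ka^2$, we get
\begin{equation}\label{Sigma}
\Sigma_{\rm tot}\le C\e\sqrt e+C\ka\sqrt{R+T}\le C\e\sqrt e+C_T\sqrt\varrho.
\end{equation}

At $t=0$, \eqref{Enu} and \eqref{quasi} give $\int\eta(U|\hat U)\,dy\le C\varrho$. In squared $L^2$ norm, the step approximation of $\hat U$ costs $CR\ka^2$ and the translation costs $C\e^2d$. By \eqref{quasi} again,
\[
\cE(0+)\le C\varrho+C\e^2e+C\Sigma_{\rm tot}^2.
\]
Now add Proposition~\ref{between} and Lemma~\ref{jump} over $[0,t]$, and use $\int D\,dt\le C_T$ and \eqref{Sigma}. This gives
\[
\mathcal F(t+)\le C\e\,e+C_T\bigl(\varrho+\sqrt{\varrho e}+\nu e\bigr).
\]
The first constant does not depend on $T$. We fix $\e$ with $C\e\le1/8$. Then we take $e$ to be a large multiple of $\varrho$, and $\nu$ small.
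\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:euler}
The boundary in \eqref{E} is non-characteristic. The derivative of $u$ along the incoming eigenvector is nonzero. Hence the following result applies.

\begin{lemm}[{\cite[Theorem~2.2]{CG}}; see also \cite{AC}]\label{process}
For boundary data $g$ and initial data $V$ of small variation, close to $u_*$ and $U_*$, problem \eqref{E} generates a process $P^g_{t,t_0}V$ of entropy solutions. It is Lipschitz in time with values in $L^1_{\rm loc}$. For piecewise constant data it is tangent to the gluing of the interior and boundary Riemann solutions. Moreover,
\[
\|P^g_{t,t_0}V-P^{g'}_{t,t_0}V'\|_{L^1(0,L)}\le C\bigl(\|V-V'\|_{L^1(0,L+C(t-t_0))}+\|g-g'\|_{L^1(t_0,t)}\bigr).
\]
\end{lemm}
The result is stated in \cite{CG} for $V-U_*\in L^1$ and with global norms. The local form follows by truncating the data and using the finite speed of propagation.

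\subsection{Return to Eulerian coordinates}
For $U=(v,h)$, let $\mathsf E_{y_0}U$ denote $(1/v,h/v)$ as a function of $x=\int_{y_0}^yv$. Let $U^\sharp$ be a step function close to $U_*$ with variation at most $1$. Suppose that the integrals of $v$ and of $v^\sharp$ over $(y_0,y_0+L')$ both exceed $L$. Then
\begin{equation}\label{coord}
\|\mathsf E_{y_0}U-\mathsf E_{y_0}U^\sharp\|_{L^1(0,L)}\le C\|U-U^\sharp\|_{L^1(y_0,y_0+L')}.
\end{equation}
Indeed, if both functions are transported by the coordinate of $U$, the bound follows from $dx=v\,dy$. Switching to the coordinate of $U^\sharp$ then moves each jump by at most $\|v-v^\sharp\|_{L^1(y_0,y_0+L')}$.

Define $V(t)=\mathsf E_{\bar y_b}U^\sharp(t)$. By Proposition~\ref{global} and \eqref{quasi}, $\int\eta(U|U^\sharp)\,dy\le C(e+\ell)\le Ce$. By \eqref{conv}, for any $L'\le C_T$,
\begin{equation}\label{L1}
\|U-U^\sharp\|_{L^1(y_b,y_b+L')}\le C_T\sqrt e.
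\end{equation}
The mass bound of Lemma~\ref{unif} allows such an $L'$ in \eqref{coord}. Moving the origin from $y_b$ to $\bar y_b$ translates the step function by $O(d)$. Hence
\begin{equation}\label{UV}
\sup_{t\le T}\|(\rho^\nu,\rho^\nu h^\nu)(t)-V(t)\|_{L^1(0,L)}\le C_T\sqrt e.
\end{equation}

We next replace $h$ by $u$. The set $\{v>2v_*\}$ has measure at most $Ce$, and $j$ is bounded in $L^2$. On the complement we use the Cauchy--Schwarz inequality and Lemma~\ref{unif}:
\[
\int_{y_b}^{y_b+L'}|j|\,dy\le C_T\sqrt e+\bigl(L'\nu\|m_1\|_{L^\infty}D\bigr)^{1/2}\le C_T\sqrt e+C_T\ka^7(1+D).
\]
Therefore
\begin{equation}\label{jest}
\int_0^T\!\!\int_0^L\rho^\nu|u^\nu-h^\nu|\,dx\,dt\le\int_0^T\!\!\int_{y_b}^{y_b+L'}|j|\,dy\,dt\le C_T\sqrt e.
\end{equation}

\subsection{Comparison with the Euler solution}
The function $V$ is piecewise constant, has small variation, and has boundary velocity $\bar g$. Its jumps are shocks or rarefactions, located at $x_\be=\int_{\bar y_b}^{X_\be}v^\sharp\,dy$. Let $(v_l,u_l)$ be the left state of $\be$, and set $\hat s_\be=u_l+s_\be v_l$. For a shock, $\hat s_\be$ is the exact Eulerian speed. For a rarefaction, it is within $O(\s_\be)$ of every speed in the fan.

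Let $L_1=L+CT$. Lemma~\ref{process} and the semigroup error formula \cite[Theorem~2.9]{Bressan} give
\begin{multline}\label{err}
\|V(t)-U^E(t)\|_{L^1(0,L)}\le C\|V(0)-U^0\|_{L^1(0,L_1)}+C\|\bar g-u_B\|_{L^1(0,T)}\\
+C\sum_{\rm restarts}\|V_+-V_-\|_{L^1(0,L_1)}+C\int_0^T\sum_\be|\s_\be|\bigl(|\dot x_\be-\hat s_\be|+\ka\bigr)dt'.
\end{multline}
The first term is at most $C_T\sqrt e$, by \eqref{UV} at $t=0$, \eqref{B} and \eqref{Enu}. The second is at most $C_T\ka$. In the third, only advances and deletions change $U^\sharp$ to the right of $\bar y_b$. By \eqref{coord}, that sum is at most $C_T(\ka^{-4}d_0+N\omega)\le C_T\ka$.

For the last term, differentiate $x_\be$. With $v_b^\sharp$ the leftmost value of $v^\sharp$,
\[
\dot x_\be=\dot X_\be v_l-\bar y_b'v_b^\sharp-\sum_{\be'<\be}\dot X_{\be'}[v]_{\be'}.
\]
Set $\xi=0$ for rarefactions. For every front, $\dot X[v]=-[u]+O(|\s\xi|+\ka|\s|)$. The jumps of $u$ in the sum add up to $u_l-\bar g$. Hence
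\begin{equation}\label{speed}
|\dot x_\be-\hat s_\be|\le C\Bigl(|\xi_\be|+\sum_{\be'}|\s_{\be'}\xi_{\be'}|+\ka+\bigl|\bar y_b'+\bar g/v_b^\sharp\bigr|\Bigr).
\end{equation}
Since $0<-\bar g/v^\sharp_b<\lambda_0$, inequality \eqref{B} gives
\[
\bigl|\bar y_b'+\bar g/v_b^\sharp\bigr|\le\bigl|y_b'+\bar g/v_b^\sharp\bigr|\le C\bigl(|u_B^\nu-\bar g|+\sqrt B+B\bigr)\big|_{y=y_b}.
\]
Also $\sum|\s_\be\xi_\be|\le C(\sqrt{\mathcal G}+\mathcal G)$, by the Cauchy--Schwarz inequality. As $\int_0^T\mathcal G\,dt\le Ce$, the last term of \eqref{err} is at most $C_T\sqrt e$.

Combining \eqref{UV}, \eqref{jest} and \eqref{err}, we bound the left side of \eqref{rate} by $C_T\sqrt e\le C_T\sqrt\varrho$. This proves Theorem~\ref{main}. \qed

\section{Proof of Theorem \ref{line}}
Let $y=0$ label the particle that starts at $x=0$. There are no boundary terms, reflections or emissions, and we take $d=0$ and $\lambda_0=c_*/2$. Lemmas~\ref{relent} and~\ref{unif} hold with $\underline u=u_*$. The estimates in the layers are unchanged. Two points require a modification.

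\subsection{The left far field}
Deletions change the leftmost state, by at most $CN\omega\le C\e\ka$ in total. We must still have $\bu=U_*$ near $-\infty$.

Choose the leftmost state of the initial configuration to be $(v_*,u_*+K\e\ka)$, with $K$ a large constant. For small $\e$, the Riemann problem between $U_*$ and the current leftmost state is then always solved by two rarefactions of strength at most $\ka$. Represent them by two additional rarefaction fronts, starting at $-2L_f-4\ell$ and $-2L_f$. Here $L_f$ is the number in \eqref{Lf}, which is known in advance and now bounds $|X_\be|$ for all the other fronts.

The additional fronts move with their reference speeds. They are not counted in $\Upsilon$ and are not moved at restarts. They never meet another front, since $L_f\ge CT$. Their layers satisfy \eqref{Rest}, which does not need a lower bound on the strength.

At each deletion of a front of strength $\s$, we recompute their two strengths. This changes $\bp^R$ by $O(|\s|)$, so \eqref{mono} still holds after increasing $K_3$. It changes $\bu$ by $O(\omega)$ on a set of length $CL_f$, so \eqref{Sigma} still holds. The additional initial entropy is at most $C\e^2\ka^2L_f\le C_T\varrho+C\e^2e$. Hence the bound $\mathcal F\le e$ of Proposition~\ref{global} remains valid.

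\subsection{The Eulerian origin}
Let $x(y,t)$ be the true particle position, so that $x_y=v$ and $x_t=u$. Define the Eulerian coordinate $x^\sharp$ of $U^\sharp$ by
\[
x^\sharp_y=v^\sharp,\qquad\int_0^1x^\sharp(y,t)\,dy=\int_0^1x(y,t)\,dy.
\]
The right side is bounded by $C_T$, by Lemma~\ref{unif}. The two coordinates agree at some point of $(0,1)$, and $|x|<L$ corresponds to $|y|\le C_T$. So the proofs of \eqref{coord}--\eqref{jest} apply, with the origin at that point.

Differentiating $x^\sharp(X_\be,t)$ gives \eqref{speed}, with the boundary term replaced by $\int_0^1|u-u^\sharp|\,dy$. By \eqref{L1} and \eqref{jest}, the time integral of this term is at most $C_T\sqrt e$. We conclude as before, with the standard Riemann semigroup \cite[Chapter~8]{Bressan} in place of Lemma~\ref{process}. \qed

\end{document}
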